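\documentclass[12pt, notitlepage]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, cite}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The error term in Selberg's central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Selberg \cite{Sel46, Sel92} showed that the real and imaginary parts of $\log\zeta(\frac12+it)$ are asymptotically Gaussian. We prove this, unconditionally, with an error term of the shape familiar from the theorems of Berry--Esseen and Cram\'er. Throughout, $T$ is large,
$$
L=\log\log T, \qquad \Phi(V)=\frac1{\sqrt{2\pi}}\int_V^\infty e^{-u^2/2}\,du,
$$
and $\rho=\beta+i\gamma$ runs over the non-trivial zeros of $\zeta(s)$. Away from the ordinates $\gamma$, the logarithm of $\zeta(\sigma+it)$ is defined by continuous variation from $\sigma=+\infty$.

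\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ such that, uniformly for $-cL^{1/6}\le V\le cL^{1/2}$,
\begin{equation}\label{main}
\frac1T\meas\Big\{T\le t\le 2T:\ \log|\zeta(\tfrac12+it)|\ge V\sqrt{L/2}\Big\}=\Phi(V)+O\Big(\frac{e^{-V^2/2}}{\sqrt L}\Big).
\end{equation}
The same formula holds for $\arg\zeta(\frac12+it)$, uniformly for $|V|\le cL^{1/2}$. In both cases the formula holds for all real $V$ with the error term $O(1/\sqrt{\log\log T})$.
\end{theorem}

The best uniform error term previously known for $\log|\zeta|$ was $O((\log L)^2/\sqrt L)$, due to Selberg and Tsang \cite{Sel92, Tsang}. For large $V$, Hagen and Heap \cite{HH} have just proved that the left side of \eqref{main} is $\sim\Phi(V)$ when $V=o(\sqrt L)$. Theorem \ref{thm1} contains both results. It sharpens the second to a relative error $O((1+V)/\sqrt L)$ for $V\ge0$, and extends it to both tails of the argument.

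We record two consequences. The second shows that our error term cannot be reduced, by any factor tending to infinity, without new information on the zeros.

\begin{corollary}\label{cor1}
There is a constant $k_0>0$ such that, uniformly for $0\le k\le k_0$,
$$
\frac1T\int_T^{2T}|\zeta(\tfrac12+it)|^{2k}\,dt=(1+O(k))(\log T)^{k^2}.
$$
\end{corollary}

\begin{corollary}\label{cor2}
Suppose that for each fixed $V$ the error in \eqref{main} is $o(1/\sqrt L)$. Then
$$
\sum_{T<\gamma\le 2T}|\beta-\tfrac12|=o(T),
$$
so that almost all zeros lie within $o(1/\log T)$ of the critical line.
\end{corollary}

Theorem \ref{thm1} gives an asymptotic formula for the probability that $\log|\zeta|$ lies in a subinterval of $[-\sqrt L,\sqrt L]$, as soon as the length of that interval tends to infinity. For shorter intervals we obtain a local limit theorem up to constants.

\begin{theorem}\label{thm2}
Uniformly for $|v|\le\sqrt L$ and $0<\epsilon\le1$ we have
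\begin{align*}
\meas\big\{T\le t\le 2T:\ \big|\log|\zeta(\tfrac12+it)|-v\big|\le\epsilon\big\}&\gg \epsilon T/\sqrt L,\\
\meas\big\{T\le t\le 2T:\ \big|\arg\zeta(\tfrac12+it)-v\big|\le\epsilon\big\}&\asymp \epsilon T/\sqrt L.
\end{align*}
The number of sign changes of $S(t)=\frac1\pi\arg\zeta(\frac12+it)$ in $[T,2T]$ is $\asymp T\log T/\sqrt{\log\log T}$.
\end{theorem}

The first measure is $O(T/\sqrt L)$ by Theorem \ref{thm1}, so for fixed $\epsilon$ its order of magnitude is also determined.

The proof of Theorem \ref{thm1} has three steps, and we need some notation to describe them. By a \emph{polynomial of height at most $y$} we mean a sum $F(t)=\sum_r c(r)r^{-it}$ over positive rationals $r=a/b$ with $a,b\le y$. We put $\|F\|^2=\sum_r|c(r)|^2$. Translating $t$ changes neither the height nor the norm.

Let $\omega(p)$ be independent random variables, uniform on the unit circle, and extend $\omega$ multiplicatively to the positive rationals. Inside an expectation, $F$ stands for $\sum_r c(r)\omega(r)$. Thus $\E F=c(1)$ and $\E|F|^2=\|F\|^2$.

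Set $R=T^{1/100}$. If $F$ and $G$ have height at most $R^2$, then each has at most $R^4$ terms, and distinct frequencies $\log r$ are at least $R^{-4}$ apart. Hence for any interval $I$
\begin{equation}\label{mv}
\int_I F(t)\overline{G(t)}\,dt=|I|\,\E[F\overline G]+O(R^8\|F\|\|G\|).
\end{equation}

The first step is to find a single mollifier that is effective against every weight $|Q|^2$ of small height.

\begin{proposition}\label{prop1}
There is a Dirichlet polynomial $M(s)$ such that, for $\frac12+\frac1{\log T}\le\sigma<1$ and every polynomial $Q$ of height at most $R$,
$$
\int_{T/2}^{4T}|1-\zeta(\sigma+it)M(\sigma+it)|^2|Q(t)|^2\,dt\ll TR^{-(\sigma-1/2)}\|Q\|^2.
$$
The implied constant is absolute.
\end{proposition}

The second step is to approximate $\log\zeta(\frac12+it)$ by
$$
\mathcal P(t;X)=\sum_{p\le X}\Big(\frac1{p^{1/2+it}}+\frac1{2p^{1+2it}}\Big),
$$
outside a set on which none of these weights can concentrate.

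\begin{proposition}\label{prop2}
For each integer $2\le m\le L^4$ there is a set $\mathcal G(m)\subset[T,2T]$ such that
\begin{equation}\label{exc}
\int_{[T,2T]\setminus\mathcal G(m)}|Q(t)|^2\,dt\ll e^{-m}\,T\|Q\|^2
\end{equation}
for every $Q$ of height at most $R$, and such that for $t\in\mathcal G(m)$
\begin{equation}\label{approx}
\log\zeta(\tfrac12+it)=\mathcal P(t;R^{1/m})-\lambda(t)+O(m),\qquad\text{where } 0\le\lambda(t)\ll m^2.
\end{equation}
Moreover, if $B$ is fixed, $t\in\mathcal G(m)$ and $|s-\frac12-it|\le B/\log T$, then $|\zeta(s)|\ll_{B,m}|\zeta(\frac12+it)|$.
\end{proposition}

The last step uses all these approximations together to replace an indicator function by a polynomial. For real $\phi$ and $v$, put $Y(t)=\re(e^{-i\phi}\log\zeta(\frac12+it))$, and let $\chi(t)$ be the indicator function of the condition $Y(t)>v$.

\begin{proposition}\label{prop3}
There is an absolute constant $\alpha_0\in(0,1)$ with the following property. Let $|v|\le L$ and $L^{-3}\le\alpha\le\alpha_0$, and put $\Delta=L^{-1/2}\exp(-\alpha v+\alpha^2L/4)$. There is a real-valued polynomial $H$ of height at most $R$ with $\|H\|\le e^{O(L)}$,
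\begin{equation}\label{EH}
\E H=\Phi\big(v/\sqrt{L/2}\big)+O(\Delta),
\end{equation}
and
\begin{equation}\label{L1}
\frac1T\int_T^{2T}|H(t)-\chi(t)|\,dt\ll
\begin{cases}\Delta&\text{if }\cos\phi\ge0,\\ \Delta+e^{-\alpha_0/(2\alpha)}&\text{if }\cos\phi<0.\end{cases}
\end{equation}
When $\alpha=L^{-3}$ we also have
\begin{equation}\label{L2}
\frac1T\int_T^{2T}|H(t)-\chi(t)|^2\,dt\ll L^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $0\le V\le c\sqrt L$ with $c$ small. Apply Proposition \ref{prop3} with $v=V\sqrt{L/2}$ and $\alpha=2v/L+L^{-1/2}$, so that $\Delta\asymp e^{-V^2/2}/\sqrt L$. If $\cos\phi\ge0$, then \eqref{mv}, \eqref{EH} and \eqref{L1} show that the mean of $\chi$ is $\Phi(V)+O(\Delta)$. If $\cos\phi<0$ the same holds for $V\le cL^{1/6}$, since then $e^{-\alpha_0/(2\alpha)}\ll\Delta$.

The choices $\phi=0,\pi$ give the two tails of $\log|\zeta|$, and $\phi=\pm\pi/2$ give those of the argument. (The level sets of these functions have measure zero.) The last assertion follows by monotonicity in $V$.
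\end{proof}

Sections 2 to 4 establish the propositions, and Sections 5 and 6 the remaining results. Section 7 describes what we have taken from earlier work, and what is left open.

\section{Proof of Proposition \ref{prop1}}

\noindent The uniformity in $Q$ comes from the following inequality.

\begin{lemma}\label{lem1}
For each prime $p$ in a finite set, let $\psi_p\ge0$ be a function on the unit circle with $|\psi_p-1|\le d_p$ and $\E\psi_p(\omega(p))\le1+d_p^2$. If $Q$ has height at most $T$ and $\kappa>0$, then
$$
\E\Big[|Q|^2\prod_p\psi_p(\omega(p))\Big]\le\|Q\|^2\exp\Big(4\kappa\log T+\sum_pd_p^2\Big(1+\frac1{\kappa\log p}\Big)\Big).
$$
\end{lemma}

\begin{proof}
Fix $p$, and put $d=d_p$ and $\tau=\kappa\log p$. Write a square integrable function on the circle as $u=u_0+u_1$, where $u_0$ is constant and $u_1$ has mean zero. Then
\begin{align*}
\E[\psi_p|u|^2]&\le\|u\|^2+d^2|u_0|^2+2d|u_0|\|u_1\|+d\|u_1\|^2\\
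&\le(1+d^2+d^2/\tau)\big(|u_0|^2+e^{2\tau}\|u_1\|^2\big),
\end{align*}
because $2d|u_0|\|u_1\|\le d^2|u_0|^2/\tau+\tau\|u_1\|^2$ and $d\le\tau+d^2/\tau$.

Let $D_p$ be the operator that fixes the constants and multiplies the other characters of the circle by $p^{2\kappa}$. We have shown that multiplication by $\psi_p$ is a positive operator bounded above by $(1+d^2+d^2/\tau)D_p$. Inequalities between positive operators are preserved under tensor products. The tensor product of the $D_p$ is diagonal in the basis $\omega(a/b)$, and when $a,b\le T$ its eigenvalue is at most $(ab)^{2\kappa}\le T^{4\kappa}$. This gives the lemma.
\end{proof}

We shall need a very smooth cutoff. Let $U=1+\sum_{j\ge1}a_jU_j$, where $a_j=j^{-3/2}/\zeta(\frac32)$ and the $U_j$ are independent and uniform on $[0,1]$. Let $w(y)$ be the probability that $U>y$, so that $w(y)=1$ for $y\le1$ and $w(y)=0$ for $y\ge2$. The mean of $e^{zU}$ is
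\begin{equation}\label{Psi}
\Psi(z)=e^z\prod_j\frac{e^{a_jz}-1}{a_jz}\ll\max(e^{\re z},e^{2\re z})\exp(-c_1|z|^{2/3})
\end{equation}
for some $c_1>0$, since the $j$-th factor is at most $\max(1,e^{a_j\re z})\min(1,2/|a_jz|)$ in size. By Perron's formula, for $x>1$,
\begin{equation}\label{perron}
\frac1{2\pi i}\int_{(b)}\Psi(z\log x)\,n^{-z}\frac{dz}z=
\begin{cases}w(\log n/\log x)&\text{if }b>0,\\ w(\log n/\log x)-1&\text{if }b<0.\end{cases}
\end{equation}
Our mollifier is
$$
M(s)=\sum_{n\le R^2}\frac{\mu(n)}{n^s}\,w\Big(\frac{\log n}{\log R}\Big).
$$

We first pass to the random model. Put $\eta=\sigma-\frac12$ and $F(t)=M(\sigma+it)Q(t)$, and let $\zeta_\omega=\sum_n\omega(n)n^{-\sigma}$, which converges in $L^2$. We claim that
\begin{equation}\label{model}
\int_{T/2}^{4T}|Q(t)-\zeta(\sigma+it)F(t)|^2\,dt\le\tfrac72T\,\E|Q-\zeta_\omega F|^2+O(T^{3/4}\|Q\|^2).
\end{equation}
Expand the square. The term $|Q|^2$ is handled by \eqref{mv}. The polynomials $F\overline Q$ and $|F|^2$ are combinations of $(h/k)^{it}$ with coprime $h,k\le R^4$, and the absolute values of their coefficients sum to $O(R^4\|Q\|^2)$. We have $\zeta(\sigma+it)=\sum_{n\le4T}n^{-\sigma-it}+O(T^{-1/2})$, and $|\log(nk/h)|\gg1/h$ when $nk\ne h$. Therefore
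$$
\int_{T/2}^{4T}\zeta(\sigma+it)\Big(\frac hk\Big)^{it}dt=\tfrac72T\,\E[\zeta_\omega\,\omega(k/h)]+O(hT^{1/2}),
$$
which handles the cross terms. For the last term, Lemma 4 of \cite{RS}, applied on three dyadic intervals, gives
\begin{align*}
\int_{T/2}^{4T}|\zeta(\sigma+it)|^2\Big(\frac hk\Big)^{it}dt
&=\int_{T/2}^{4T}\Big(\frac{\zeta(2\sigma)}{(hk)^{\sigma}}+\Big(\frac t{2\pi}\Big)^{1-2\sigma}\frac{\zeta(2-2\sigma)}{(hk)^{1-\sigma}}\Big)dt\\
&\qquad+O(T^{1-\sigma+\epsilon}\min(h,k)).
\end{align*}
Here $\zeta(2\sigma)(hk)^{-\sigma}=\E[|\zeta_\omega|^2\omega(k/h)]$. Summing $(hk)^{\sigma-1}$ against the coefficients of $|F|^2$ gives
$$
\E\Big[|F|^2\prod_{p\le R^2}\ \sum_{n\in\mathbb Z}p^{(\sigma-1)|n|}\omega(p)^n\Big],
$$
which is non-negative by the positivity of the Poisson kernel. Since $\zeta(2-2\sigma)<0$, the second main term may be dropped. The errors total $O(T^{1/2+\epsilon}R^8\|Q\|^2)$, and \eqref{model} is proved.

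Now compare coefficients, using \eqref{perron}. We find that, in $L^2$,
\begin{equation}\label{int}
\zeta_\omega F-Q=\frac1{2\pi i}\int_{(-\eta/2)}Z_zQ\;\Psi(z\log R)\frac{dz}z,
\end{equation}
where
$$
Z_z=\sum_n\frac{\omega(n)}{n^\sigma}\prod_{p|n}(1-p^{-z})=\prod_p\Big(1+\frac{(1-p^{-z})\omega(p)}{p^\sigma-\omega(p)}\Big).
$$
The partial products converge in $L^2$, and each factor has mean $1$. So we may apply Lemma \ref{lem1} to the squared moduli of the factors, with
$$
d_p\ll p^{-(1+\eta)/2}\min(1,|z|\log p).
$$
Chebyshev's bounds give
$$
\sum_pd_p^2\ll\sum_p\frac{(|z|\log p)^{1/2}}{p^{1+\eta}}\ll(|z|\log T)^{1/2},\qquad\sum_p\frac{d_p^2}{\log p}\ll|z|.
$$
With $\kappa=(|z|/\log T)^{1/2}$ we obtain $\E|Z_zQ|^2\le\exp(O(\sqrt{|z|\log T}))\|Q\|^2$. The decay in \eqref{Psi} outweighs this growth, and $|z|\ge1/(2\log T)$ on the line of integration. Hence \eqref{int} has norm $O(R^{-\eta/2}\|Q\|)$. With \eqref{model}, this proves the proposition.

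\section{Proof of Proposition \ref{prop2}}

\noindent In this section $X=R^{1/m}$, $x=\sqrt X$ and $\delta=1/\log x$, so that $\delta\log T=200m$. Call a set $\mathcal E\subset[T,2T]$ \emph{small} if $\int_{\mathcal E}|Q|^2\ll e^{-m}T\|Q\|^2$ for every $Q$ of height at most $R$.

\begin{lemma}\label{lem2}
Let $F(t)=\sum_{p\le X}f(p)p^{-1/2-it}$ with $|f(p)|\le\log p/\log X$. For a suitable absolute constant $C$, the set on which $|F(t)|>C\sqrt m$ is small.
\end{lemma}

\begin{proof}
Let $u^4=1$. Apply Lemma \ref{lem1} with $\psi_p=\exp(\sqrt{m/p}\,\re(uf(p)\omega(p)))$ and $\kappa=m/\log T$. We may take $d_p\ll\sqrt{m/p}\,\log p/\log X$, this quantity being bounded. The result is
$$
\E\big[e^{\sqrt m\re(uF)}|Q|^2\big]\le e^{O(m)}\|Q\|^2.
$$
Since $(\sqrt{m/2}\,|F|)^{2m}\le(2m)!\sum_{u^4=1}e^{\sqrt m\re(uF)}$, it follows that $\|F^mQ\|^2\le(C'm)^m\|Q\|^2$ with $C'$ absolute. As $F^mQ$ has height at most $R^2$, we conclude by \eqref{mv} and Markov's inequality.
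\end{proof}

Let $A\ge2$ be an absolute constant to be fixed below. Put $a=A\delta$, $s_1=\frac12+a+it$, $w_n=w(\log n/\log x)$ and $D(s)=\sum_n\Lambda(n)w_nn^{-s}$. We define $\mathcal G(m)$ by three conditions.
\begin{enumerate}
\item[(a)] Every zero with $|\beta-\frac12|>\delta$ satisfies $|t-\gamma|>\delta X^{|\beta-1/2|}$.
\item[(b)] For a suitable constant $C_A$, we have $\delta|D(s_1)|\le C_Am$ and
$$
\Big|\sum_{n\ge2}\frac{\Lambda(n)w_n}{n^{s_1}\log n}-\mathcal P(t;X)\Big|\le C_Am.
$$
\item[(c)] Every zero satisfies $|t-\gamma|\ge\delta e^{-2m}$.
\end{enumerate}

Suppose that (a) fails. By symmetry it fails for a zero with $\beta>\frac12+\delta$. At this zero $1-\zeta M=1$, so the mean of $|1-\zeta M|^2$ over the disc of radius $r=1/\log T$ about it is at least $1$. By the Vinogradov--Korobov zero-free region the disc lies in $\re s<1$. Hence
$$
1\ll(\log T)^2\int_{\delta-r}^{1/2}\int_{|u|\le3\delta X^\eta}\big|(1-\zeta M)(\tfrac12+\eta+it+iu)\big|^2\,du\,d\eta.
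$$
Multiply by $|Q(t)|^2$, integrate over $t$, and apply Proposition \ref{prop1} to the translates of $Q$. This gives the bound
$$
\ll T\|Q\|^2(\log T)^2\int_{\delta-r}^{1/2}\delta\,(X/R)^\eta\,d\eta\ll me^{-2m}T\|Q\|^2,
$$
so (a) fails only on a small set.

Next, $w_nn^{-a}-1\ll_A\log n/\log X$. In both expressions in (b), therefore, the squares and higher powers of primes contribute $O_A(1)$, and the primes contribute a bounded multiple of a sum covered by Lemma \ref{lem2}. So (b) also fails only on a small set.

Now assume (a) and (b). Write $b=\beta-\frac12$ and $y=t-\gamma$, and put
$$
\mathcal N=\sum_\rho\frac{\delta^2}{\delta^2+y^2}.
$$
We show by Selberg's method that $\mathcal N\ll m$. Let $s=\sigma+it$ with $\sigma\ge\frac12+a$. Express $D(s)$ as an integral using \eqref{perron}, and move the line to $\re(s+z)=-\frac12$. This gives
$$
D(s)=-\frac{\zeta'}\zeta(s)-\sum_\rho\frac{\Psi((\rho-s)/\delta)}{\rho-s}+O(x^{1/2-\sigma}).
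$$
If $b\le\delta$, then $|s-\rho|^2\ge\delta^2+y^2$, and by \eqref{Psi} the numerator is $\ll x^{1/2-\sigma}\delta/|s-\rho|$. If $b>\delta$, then by (a) we have $|y|>\delta$, and the numerator is $\ll x^{1/2-\sigma}X^b(\delta/y)^2\le x^{1/2-\sigma}\delta/|y|$. Thus
\begin{equation}\label{expl}
\frac{\zeta'}\zeta(s)=-D(s)+O\big(x^{1/2-\sigma}(1+\mathcal N/\delta)\big),
\end{equation}
with an implied constant independent of $A$.

By (a), every zero satisfies $b^2\le(a^2+y^2)/4$, and so $|s_1-\rho|^2\asymp a^2+y^2$. The average of $\re(s_1-\rho)^{-1}$ over the two zeros $\rho$ and $1-\overline\rho$ is then
$$
\frac{a(a^2+y^2-b^2)}{|s_1-\rho|^2\,|s_1-1+\overline\rho|^2}\gg\frac a{a^2+y^2}\ge\frac1{A\delta}\cdot\frac{\delta^2}{\delta^2+y^2}.
$$
Since $\sum_\rho\re(s_1-\rho)^{-1}=\re\frac{\zeta'}\zeta(s_1)+O(\log T)$, we deduce from \eqref{expl} that
$$
\mathcal N/A\ll m+\delta|D(s_1)|+e^{-A}\mathcal N.
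$$
Fix $A$ so large that the last term can be absorbed on the left. Using (b), \eqref{expl}, and the integral of \eqref{expl} over $\sigma$, we arrive at
\begin{equation}\label{three}
\mathcal N\ll m,\qquad\delta\,\frac{\zeta'}\zeta(s_1)\ll m,\qquad\log\zeta(s_1)=\mathcal P(t;X)+O(m).
\end{equation}

We can now treat (c). Let $\mathcal E$ be the set where (a) and (b) hold but (c) fails. Cut $[T,2T]$ into intervals $I$ of length between $\delta/2$ and $\delta$. If $I$ meets $\mathcal E$, then by \eqref{three} there are $O(m)$ ordinates within $\delta$ of $I$, and so $\meas(I\cap\mathcal E)\ll me^{-2m}\delta$. Also
$$
\delta\max_I|Q|^2\ll\int_I(|Q|^2+\delta^2|Q'|^2),\qquad\|Q'\|\le\|Q\|\log R.
$$
Summing over $I$ and using \eqref{mv}, we get $\int_{\mathcal E}|Q|^2\ll m^3e^{-2m}T\|Q\|^2$. This completes the proof of \eqref{exc}.

It remains to pass from $s_1$ to the critical line when $t\in\mathcal G(m)$. For $|s-s_1|\le1$ put $u_\rho=(s_1-s)/(s_1-\rho)$. Hadamard's product, Stirling's formula and \eqref{three} give
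\begin{equation}\label{had}
\log\zeta(s)=\log\zeta(s_1)+\sum_\rho\big(u_\rho+\log(1-u_\rho)\big)+O\Big(\frac{m|s-s_1|}\delta\Big).
\end{equation}
This holds for the real parts in general. For $s=\frac12+it$ it holds in full, with principal values in the sum, as one sees by integrating $\zeta'/\zeta$ horizontally. Note that $\sum_\rho|u_\rho|^2\ll m|s-s_1|^2/\delta^2$.

Take $s=\frac12+it$. Then $u_\rho\ll1$ and $|1-u_\rho|\gg\min(1,|y|/\delta)$. A zero with $|y|\ge\delta$ contributes $O(|u_\rho|^2)$ to \eqref{had}. Each of the $O(m)$ other zeros contributes $-\log^+(1/|1-u_\rho|)+O(1)$, and this logarithm is $O(m)$ by (c). This proves \eqref{approx}.

Finally, $\re(u+\log(1-u))\le|u|^2/2$ for all $u$. So for $|s-\frac12-it|\le B/\log T$, \eqref{had} gives
$$
\log|\zeta(s)|\le\log|\zeta(s_1)|+O_B(m)\le\log|\zeta(\tfrac12+it)|+O_B(m^2),
$$
which is the last assertion of the proposition.

\section{Proof of Proposition \ref{prop3}}

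\noindent Let $m_0$ be a large absolute integer, put $m_j=2^jm_0$, and let $J$ be the first index with $m_J\ge L^3$. For $0\le j\le J$ put
$$
X_j=R^{1/m_j},\qquad S_j=\re\big(e^{-i\phi}\mathcal P(t;X_j)\big),\qquad P_j=S_j-S_{j+1},
$$
with $S_{J+1}=0$. The $P_j$ involve disjoint sets of primes, so they are independent in the random model. Define
$$
E_j(z)=\sum_{0\le k\le\ell_j}\frac{(zP_j)^k}{k!},\qquad\ell_j=\lceil100m_j^{2/3}\rceil.
$$
The height of $\prod_jE_j(z)$ is at most $\prod_jX_j^{2\ell_j}$, which is at most $R$ when $m_0$ is large. Fix a smooth even function $0\le K\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. We take
\begin{equation}\label{H}
H(t)=\frac1{2\pi}\int K(\tau)\,e^{-zv}\prod_{j=0}^JE_j(z)\,\frac{d\tau}z,\qquad z=\alpha+i\tau.
\end{equation}
This is real, since $K$ is even.

For use in Section 5 we include a shift in the next lemma. A superscript $h$ means that $t$ is replaced by $t+h$. Put
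$$
L_j=\sum_{p\le X_j}\frac1p,\qquad\Theta_j(h)=\sum_{p\le X_j}\frac{1-\cos(h\log p)}p.
$$

\begin{lemma}\label{lem3}
For fixed $C$ we have $\E e^{C|P_j|}\ll1$ when $j<J$, and $\E e^{C|P_J|}\le e^{O(L)}$. Further, uniformly for $|z|,|z'|\le4$, real $h$ and $0\le j\le J$,
$$
\E\prod_{n=j}^JE_n(z)E_n^h(z')\ll\Big|\exp\Big(\frac{(z+z')^2}4L_j-\frac{zz'}2\Theta_j(h)\Big)\Big|.
$$
\end{lemma}

\begin{proof}
Let $y_p$ be the contribution of the prime $p$ to $S_0$. For bounded $z$ and $z'$, Taylor expansion gives
$$
\E e^{zy_p+z'y_p^h}=\exp\Big(\frac{(z+z')^2-2zz'(1-\cos(h\log p))}{4p}\Big)\big(1+O(p^{-3/2})\big).
$$
The sum of $1/p$ over the primes in $P_n$ is $O(1)$ for $n<J$ and $O(L)$ for $n=J$. The first assertions follow.

Let $\Gamma_n$ be the product of the exponentials above over the primes in $P_n$. Then $|\Gamma_n|\gg1$ for $n<J$, and $|\Gamma_J|\ge e^{-O(L)}$. Since
$$
|E_n(z)|\le e^{|zP_n|},\qquad|E_n(z)-e^{zP_n}|\le e^{-\ell_n}e^{e|zP_n|},
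$$
and $\ell_J\ge L^2$, we find that
$$
\E[E_n(z)E_n^h(z')]=\Gamma_n\Big(\prod_{p\text{ in }P_n}\big(1+O(p^{-3/2})\big)+O(e^{-\ell_n/2})\Big).
$$
Multiplying over $n$ finishes the proof.
\end{proof}

In particular $\E H^4\le e^{O(L)}$, and so $\|H\|\le e^{O(L)}$. Since $L_0=L+O(1)$, we may write
\begin{equation}\label{g}
\E\prod_{n=0}^JE_n(z)E_n^h(z')=g_h(z,z')\exp\Big(\frac{(z+z')^2}4L-\frac{zz'}2\Theta_0(h)\Big),
\end{equation}
where $g_h$ is entire, $g_h(0,0)=1$, and $g_h\ll1$ for $|z|,|z'|\le4$. Hence $g_0(z,0)=1+O(|z|)$, and
$$
\E H=\frac1{2\pi}\int K(\tau)e^{-zv+z^2L/4}g_0(z,0)\frac{d\tau}z=\frac1{2\pi}\int_{-\infty}^\infty e^{-zv+z^2L/4}\frac{d\tau}z+O(\Delta).
$$
The main term here equals $\Phi(v/\sqrt{L/2})$, which proves \eqref{EH}.

To compare $H$ with $\chi$, let $\mathcal A_j$ be the set of $t\in\mathcal G(m_j)$ with $|P_j|\le m_j^{2/3}$. Partition $[T,2T]$ into sets $\mathcal B_0,\dots,\mathcal B_{J+1}$, by putting $t$ in $\mathcal B_j$ when $j$ is the least index such that $t\in\mathcal A_n$ for all $j\le n\le J$.

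If $1\le j\le J$ then $\mathcal B_j$ is disjoint from $\mathcal A_{j-1}$. Apart from $O(1)$ coming from the squares of primes, $P_{j-1}$ is twice the real part of a sum covered by Lemma \ref{lem2} with $m=m_{j-1}$. That lemma and \eqref{exc} therefore give
\begin{equation}\label{Bj}
\int_{\mathcal B_j}|Q(t)|^2\,dt\ll e^{-m_j/2}\,T\|Q\|^2\qquad(0\le j\le J)
\end{equation}
for all $Q$ of height at most $R$; the case $j=0$ follows from \eqref{mv}.

With $k=\lfloor L^2\rfloor$, the polynomial $P_J^k$ has height at most $R$, and
$$
\E P_J^{2k}\le(2k)!\,8^{-2k}\,\E e^{8|P_J|}\le(k/4)^{2k}e^{O(L)}.
$$
Together with \eqref{mv} and \eqref{exc}, this gives $\meas\mathcal B_{J+1}\ll Te^{-L^2}$. By Cauchy--Schwarz and our bound for $\E H^4$, the set $\mathcal B_{J+1}$ contributes $O(\Delta)$ to both \eqref{L1} and \eqref{L2}.

On the other sets $\mathcal B_j$ we use the weight $|Q_j|^2$, where
$$
Q_j(t)=\int_0^1e^{-\tau}e^{-zv}\prod_{n=j}^JE_n(z)\,d\tau,\qquad z=\frac\alpha2+i\tau.
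$$
Since $L/2\le L_j\le L+O(1)$, Lemma \ref{lem3} gives
\begin{equation}\label{Qnorm}
\|Q_j\|^2\ll e^{-\alpha v+\alpha^2L/4}\int_0^1\!\!\int_0^1e^{-(\tau-\tau')^2L/8}\,d\tau\,d\tau'\ll\Delta.
\end{equation}
Put $F_j(z)=\prod_{n<j}E_n(z)$, and let $b_j(t)$ be the mean of $|F_j(z)|$ over the circle $|z|=4$. As $F_j(0)=1$, we have $b_j\ge1$.

\begin{lemma}\label{lem4}
Let $t\in\mathcal B_j$ with $j\le J$, and write $x=S_j-v$. Then
$$
\frac{e^{\alpha x}}{1+x^2}\le4|Q_j(t)|^2\qquad\text{and}\qquad H(t)-\mathbf 1_{x>0}\ll b_j(t)\frac{e^{\alpha x}}{1+x^2}.
$$
\end{lemma}

\begin{proof}
For $n\ge j$ and $|z|\le4$ we have $|zP_n|\le\ell_n/25$, and so $|E_n(z)e^{-zP_n}-1|\le e^{-\ell_n}$. Therefore
$$
e^{-zv}\prod_{n=j}^JE_n(z)=e^{zx}(1+\varepsilon(z)),
$$
where $\varepsilon$ is entire, $\varepsilon(0)=0$, and $|\varepsilon(z)|\le\frac1{100}$ for $|z|\le4$. By Cauchy's estimate $|\varepsilon'(z)|\le\frac1{100}$ for $|z|\le2$. One integration by parts shows that
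$$
(1-ix)e^{-\alpha x/2}Q_j=(1-ix)\int_0^1e^{(ix-1)\tau}\big(1+\varepsilon(\tfrac\alpha2+i\tau)\big)\,d\tau
$$
is within $\frac3{100}$ of $1-e^{ix-1}$. Its modulus is thus at least $\frac12$, which is the first claim.

Next write $(1+\varepsilon(z))F_j(z)=1+zG(z)$. By Cauchy's formula, $G$ and its first two derivatives are $O(b_j)$ for $|z|\le2$. With $z=\alpha+i\tau$ we have
$$
H=\frac1{2\pi}\int K(\tau)e^{zx}\frac{d\tau}z+\frac1{2\pi}\int K(\tau)e^{zx}G(z)\,d\tau.
$$
The second term is $\ll b_je^{\alpha x}/(1+x^2)$, on integrating by parts twice. If $|x|\le1$ the first term is $O(1)$, because $0\le\int K(\tau)\,d\tau/z\le\pi$. If $|x|>1$, then by Perron's formula the first term equals
$$
\mathbf 1_{x>0}-\frac{e^{\alpha x}}{2\pi}\int_{-\infty}^\infty\frac{1-K(\tau)}{\alpha+i\tau}e^{i\tau x}\,d\tau=\mathbf 1_{x>0}+O\Big(\frac{e^{\alpha x}}{x^2}\Big),
$$
again after two integrations by parts.
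\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
The polynomials $F_j(z)$ and $Q_j$ involve disjoint sets of primes. So by Lemma \ref{lem3}, $\|F_j(z)^2Q_j\|\le C^j\|Q_j\|$ for $|z|=4$, with $C$ absolute. Cauchy--Schwarz, \eqref{mv}, \eqref{Bj} and \eqref{Qnorm} now give
\begin{equation}\label{bQ}
\int_{\mathcal B_j}b_j^2|Q_j|^2\le\max_{|z|=4}\Big(\int_{\mathcal B_j}|Q_j|^2\Big)^{\frac12}\Big(\int_T^{2T}|F_j(z)^2Q_j|^2\Big)^{\frac12}\ll C^je^{-m_j/4}\,T\Delta.
\end{equation}
The sum over $j$ is $O(T\Delta)$. By Lemma \ref{lem4}, this bounds $\sum_j\int_{\mathcal B_j}|H-\mathbf 1_{x>0}|$.

It remains to replace $\mathbf 1_{x>0}$ by $\chi$. On $\mathcal B_j$ we have $Y-v=x-\lambda\cos\phi+O(m_j)$, by \eqref{approx}. Suppose first that $\cos\phi\ge0$. The two indicators can then differ only if $-C_1m_j\le x\le C_1m_j^2$, with $C_1\ge1$ absolute. By Lemma \ref{lem4},
$$
|\chi-\mathbf 1_{x>0}|\ll m_j^4e^{C_1\alpha m_j}|Q_j|^2.
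$$
Take $\alpha_0=1/(4C_1)$. By \eqref{Bj} and \eqref{Qnorm}, the integral of the right side over $\mathcal B_j$ is $\ll m_j^4e^{-m_j/4}T\Delta$, and the sum over $j$ is $O(T\Delta)$.

If $\cos\phi<0$, the indicators can differ only if $|x|\le C_1m_j^2$, and $e^{C_1\alpha m_j}$ must be replaced by $e^{C_1\alpha m_j^2}$. The same estimate results as long as $m_j\le\alpha_0/\alpha$. By \eqref{Bj} with $Q=1$, the remaining sets $\mathcal B_j$ have total measure $\ll Te^{-\alpha_0/(2\alpha)}$. This proves \eqref{L1}.

Finally let $\alpha=L^{-3}$, so that $\Delta\asymp L^{-1/2}$. On $\mathcal B_j$ we have $x\ll L^2$, and so $e^{\alpha x}\asymp1$. Lemma \ref{lem4} then gives $|H-\mathbf 1_{x>0}|^2\ll b_j^2|Q_j|^2$. Hence \eqref{L2} follows from \eqref{bQ} and the bounds just found for $|\chi-\mathbf 1_{x>0}|$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\noindent The idea is to count how often $Y(t)$ crosses the level $v$. Let $|v|\le2\sqrt L$, and define $H$ by \eqref{H} with $\alpha=L^{-3}$. Let $h=B/\log T$ with $B\ge1$ fixed, and write $\Theta=\Theta_0(h)$. By Mertens' estimate and partial summation, $\Theta=\log B+O(1)$ for large $T$.

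\begin{lemma}\label{lem5}
We have
$$
\|H-H^h\|^2=\frac{e^{-v^2/L}}{\pi\sqrt L}\Big(\sqrt{2\Theta}+O(\log(2+\Theta))\Big)+O_B\Big(\frac1L\Big).
$$
\end{lemma}

\begin{proof}
The left side is $2\E H^2-2\E[HH^h]$. By \eqref{g}, with $z=\alpha+i\tau$ and $z'=\alpha+i\tau'$, it equals
$$
\frac1{2\pi^2}\iint K(\tau)K(\tau')\,e^{-(z+z')v+(z+z')^2L/4}\,\Xi(z,z')\,d\tau\,d\tau',
$$
where
$$
\Xi(z,z')=g_h(z,z')\frac{1-e^{-zz'\Theta/2}}{zz'}+\frac{g_0(z,z')-g_h(z,z')}{zz'}.
$$
The functions $g_0$ and $g_h$ agree when $z=0$ or $z'=0$. So the last fraction is entire, and it is bounded independently of $B$ for $|z|,|z'|\le4$.

Put $u=\tau+\tau'$. The exponential is $e^{-iuv-u^2L/4}(1+O(L^{-2}))$, while
$$
K(\tau')\Xi(z,z')=K(\tau)\Xi(i\tau,-i\tau)+O_B(|u|+\alpha).
$$
Integrating over $u$, we obtain
$$
\frac{e^{-v^2/L}}{\pi^{3/2}\sqrt L}\int K(\tau)^2\Big((1+O(|\tau|))\frac{1-e^{-\tau^2\Theta/2}}{\tau^2}+O(1)\Big)d\tau+O_B\Big(\frac1L\Big).
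$$
The integral is $\sqrt{2\pi\Theta}+O(\log(2+\Theta))$, as required.
\end{proof}

With $B=1$, Lemma \ref{lem5}, \eqref{mv} and \eqref{L2} give
\begin{equation}\label{up}
\meas\{T\le t\le2T-h:\ \chi(t)\ne\chi(t+h)\}\ll T/\sqrt L.
\end{equation}
For a lower bound, let $\mathcal C$ be the set of $t\in[T+h,2T-2h]$ for which both $t$ and $t+h$ lie in $\mathcal G(m)$. Apply \eqref{exc} to $H-H^h$ and to its translate by $-h$. If $m$ is a large absolute constant, we find that $\int_{\mathcal C}|H-H^h|^2\ge\frac12T\|H-H^h\|^2$. By \eqref{L2} and the triangle inequality,
$$
\Big(\frac1T\int_{\mathcal C}|\chi(t)-\chi(t+h)|^2\,dt\Big)^{1/2}\ge\frac{\|H-H^h\|}{\sqrt2}-O(L^{-1/4}),
$$
with an implied constant independent of $B$. By Lemma \ref{lem5}, we may therefore fix $B$ so large that
\begin{equation}\label{low}
\meas\{t\in\mathcal C:\ \chi(t)\ne\chi(t+h)\}\gg T/\sqrt L.
\end{equation}

First take $Y=\log|\zeta|$, and let $t$ be counted in \eqref{low}. At one of the points $t$ and $t+h$ we have $Y\le v$. The last part of Proposition \ref{prop2} and Cauchy's estimate then give $\zeta'(\frac12+iu)\ll e^v/h$ for $t-h\le u\le t+2h$. By continuity, $|\zeta(\frac12+iu)|=e^v$ for some $u\in[t,t+h]$. Hence $|Y(u)-v|\le\epsilon$ on a subset of $[t-h,t+2h]$ of measure $\gg\epsilon h$. Integrating over the $t$ counted in \eqref{low} proves the first assertion of the theorem.

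Now take $Y=\arg\zeta$. Away from the ordinates, $Y(t)=\pi N(t)-\theta(t)-\pi$, where $N(t)$ counts the zeros with $0<\gamma\le t$ and $\theta$ is the Riemann--Siegel theta function. On $[T,2T]$ we have $\frac13\log T\le\theta'(t)\le\log T$. Let $n(v)$ be the number of $t\in[T,2T]$, not ordinates, with $Y(t)=v$. A change of variable gives
$$
\meas\{T\le t\le2T:\ |Y(t)-v|\le\epsilon\}\asymp\frac1{\log T}\int_{v-\epsilon}^{v+\epsilon}n(u)\,du.
$$
All jumps of $Y$ are upward, so $Y-v$ passes from positive to negative exactly at the points counted by $n(v)$. It therefore has $2n(v)+O(1)$ sign changes. So it suffices to prove that
$$
n(v)\asymp T\log T/\sqrt L\qquad(|v|\le\sqrt L+1).
$$

The lower bound follows from \eqref{low}, since each $t$ counted there is within $h$ of a sign change. For the upper bound take $h=1/\log T$. The points $t_0$ counted by $n(v)$ satisfy $\theta(t_0)\equiv-v\pmod\pi$, so they are more than $h$ apart. Discard the $O(1)$ points within $h$ of $T$ or $2T$. For $t_0-h<t<t_0$ we have $Y(t)\le v+1$ and $Y(t+h)\ge v-1$. So either $|Y(t)-v|\le2$, or $Y(t)<v-2<Y(t+h)$. Each alternative holds on a set of measure $O(T/\sqrt L)$: the first by Theorem \ref{thm1}, and the second by \eqref{up} at the level $v-2$. Thus $hn(v)\ll T/\sqrt L$, and the theorem is proved.

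\section{Proof of Corollaries \ref{cor1} and \ref{cor2}}

\noindent Let $Y=\log|\zeta|$, and let $\mathcal R(v)$ be the error term in \eqref{main} at $V=v/\sqrt{L/2}$. In the range of Theorem \ref{thm1} we have $\mathcal R(v)\ll L^{-1/2}e^{-v^2/L}$. To the right of this range, monotonicity and the mean square of $\zeta(\frac12+it)$ give
$$
\mathcal R(v)\ll\min(e^{-c^2L/2},\,e^{L-2v}).
$$
To the left, monotonicity and Selberg's bound $\int_T^{2T}Y(t)^2\,dt\ll TL$ (see \cite{Sel92, Tsang}) give
$$
\mathcal R(v)\ll\min(e^{-c^2L^{1/3}/2},\,L/v^2).
$$
If $k_0$ is small, the values of $v$ outside the range therefore contribute $o(1)$ to $\int e^{2kv}|\mathcal R(v)|\,dv$, uniformly for $0\le k\le k_0$. Corollary \ref{cor1} follows, since
$$
\frac1T\int_T^{2T}e^{2kY(t)}\,dt-e^{k^2L}=2k\int_{-\infty}^\infty e^{2kv}\mathcal R(v)\,dv\ll ke^{k^2L}.
$$

Similarly,
$$
\frac1T\int_T^{2T}Y(t)\,dt=\int_{-\infty}^\infty\mathcal R(v)\,dv=\int_{-cL^{1/6}}^{cL^{1/2}}\sqrt{L/2}\;\mathcal R\big(V\sqrt{L/2}\big)\,dV+o(1).
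$$
The last integrand is $O(e^{-V^2/2})$, and under the hypothesis of Corollary \ref{cor2} it tends to zero pointwise. So the left side is $o(1)$, by dominated convergence. Corollary \ref{cor2} now follows from Littlewood's formula \cite[Chapter 9]{Tit}
$$
\int_T^{2T}\log|\zeta(\tfrac12+it)|\,dt=\pi\sum_{T<\gamma\le2T}|\beta-\tfrac12|+O(\log T).
$$

\section{Discussion}

\noindent Selberg and Tsang bound the moments of $\log\zeta-\mathcal P$, and then discard the set where this difference is large. For that set to have measure $O(T/\sqrt L)$, the threshold must be a power of $\log L$, and this is the source of their extra factor. The proof of Radziwi\l\l{} and Soundararajan \cite{RS} can be made quantitative, but has not led to a better bound; Hsu and Wong \cite{HW} give a recent account of the problem. Proposition \ref{prop2} shows instead that the difference is usually bounded even after conditioning on the value of $\mathcal P$.

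In the tails, Radziwi\l\l{} \cite{Rad} obtained the Gaussian asymptotic for $V\le L^{1/10-\epsilon}$, and conjectured the range $V=o(\sqrt L)$ now established in \cite{HH}. Inoue \cite{Inoue} had proved the corresponding upper bound for $V=o(L^{1/6})$. When $V\asymp\sqrt L$, the error term in \eqref{main} is comparable to the main term, and \cite{Rad} predicts that the asymptotic does change by a constant factor there. Bounds of the right order for $\log|\zeta|$ in this regime are due to Arguin and Bailey \cite{AB} and to Arguin and Creighton \cite{AC}.

Several of our tools are borrowed. The deterministic part of Section 3 follows Selberg \cite{Sel46}, with a smoother weight. Truncated exponentials over blocks of primes come from \cite{Rad}, from Harper \cite{Harper}, and from \cite{RS2}. Their use inside a Fourier integral, to confine a prime sum to a unit interval, follows Arguin, Bourgade and Radziwi\l\l{} \cite{ABR} and Hagen and Heap. In particular, close relatives of our $Q_j$, and of the integration by parts in Lemma \ref{lem4}, appear in \cite[Sections 3 and 4]{HH}.

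The main new ingredient is the uniformity in $Q$ of Propositions \ref{prop1} and \ref{prop2}. It allows us to treat every scale $m$ at once, down to bounded $m$, and it is as effective for the argument as for the modulus. It rests on Lemma \ref{lem1}, which was suggested by the standard bounds for creation operators in terms of the energy on Fock space.

For the number of sign changes of $S(t)$, Selberg \cite{Sel92} put forward the asymptotic formula $T\log T/\sqrt{\pi L}$; see \cite{IK} for background. We know of no published proof of that formula, nor of the order of magnitude given in Theorem \ref{thm2}.

Our results fall short of the expected truth in three ways. First, the conjectures of Keating and Snaith \cite{KS} suggest that for fixed $V$ the error in \eqref{main} is $O(1/L)$. We have not proved this, and Corollary \ref{cor2} shows what even $o(1/\sqrt L)$ would entail. Second, we have not proved an asymptotic formula in Theorem \ref{thm2}. Our argument controls the size of $\log\zeta-\mathcal P$, but does not exclude a correlation between this difference and, say, the fractional part of $\re\mathcal P$. Third, the exponent $\frac16$ for the left tail of $\log|\zeta|$ should presumably be $\frac12$. It comes from the bound $\lambda\ll m^2$ in \eqref{approx}, which allows for a cluster of about $m$ zeros at distance $\delta e^{-2m}$ from $\frac12+it$. A larger exponent appears to require better bounds for the frequency of such clusters.

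\end{document}
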